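\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Spectral gaps for K\"ahler--Einstein point processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
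We prove that the Langevin dynamics of Berman's canonical point processes has a spectral gap bounded below independently of the number of points. This holds in every dimension, on all canonically polarized manifolds and on all K\"ahler--Einstein Fano manifolds without holomorphic vector fields. The proof starts from one-site estimates for plurisubharmonic weights. In the canonically polarized case they tensorize by negative correlation. In the Fano case they tensorize by the Bochner--Kodaira formula and a large deviation bound for the singularities of the section vanishing at random points.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{The model}
Let $X$ be a connected compact complex manifold of dimension $n$ such that $L=\beta K_X$ is ample for a sign $\beta\in\{1,-1\}$. Thus $X$ is canonically polarized if $\beta=1$ and Fano if $\beta=-1$. Put
\[
 H_k=H^0(X,kL),\qquad N=N_k=\dim H_k\asymp k^n,
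\]
and let $e_1,\dots,e_N$ be a basis of $H_k$. The expression $|\det(e_i(x_j))|^{2\beta/k}$ transforms as a measure on $X^N$. If its mass $Z_k$ is finite, then
\begin{equation}\label{eq:law}
 \mu_k=\frac1{Z_k}\bigl|\det(e_i(x_j))\bigr|^{2\beta/k}
\end{equation}
is a symmetric probability measure that does not depend on the basis. It is the \emph{canonical point process} of Berman \cite{Ber17,Ber18}, who introduced it to construct K\"ahler--Einstein metrics by sampling. For $n=1$ it is a mean-field gas with logarithmic repulsion or attraction. For $n\ge2$ the energy is not a sum of pair interactions, and it is singular along a divisor much larger than the collision set.

Fix a Riemannian metric $g$ on $X$, and let $p_k$ be the density of $\mu_k$ with respect to the Riemannian volume of $X^N$. The overdamped Langevin dynamics that samples \eqref{eq:law} is
\begin{equation}\label{eq:sde}
 \dd x_i(t)=\nabla_i\log p_k(x(t))\dd t+\sqrt2\dd B_i(t),\qquad i=1,\dots,N,
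\end{equation}
with independent Brownian motions $B_i$ on $X$. We realize it through the closure of
\[
 \cE_k(f,f)=\sum_{i=1}^N\int_{X^N}|\nabla_if|^2\dd\mu_k,\qquad f\in C^\infty(X^N).
\]
This form is closable because $p_k$ is smooth and positive off a closed null set. Its spectral gap is
\[
 \lambda_k=\inf_{f\not\equiv\mathrm{const}}\frac{\cE_k(f,f)}{\Var_{\mu_k}(f)}.
\]
No symmetry is imposed on $f$, so a lower bound on $\lambda_k$ also applies to unlabelled particles.

Langevin sampling of measures of this type is discussed in \cite[Section 7.3]{Ber19}. Berman and \"Onnheim \cite{BO} began the study of the dynamics, but worked with a real, toric analogue because of the singularity and nonlinearity of the complex problem. Since the Einstein metric appears only in the limit $k\to\infty$, a basic question is whether the relaxation time $1/\lambda_k$ stays bounded in this limit. We show that it does.

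\begin{theorem}\label{thm:main}
Assume that either
\begin{enumerate}
\item[(i)] $K_X$ is ample, or
\item[(ii)] $X$ is a Fano manifold with a K\"ahler--Einstein metric and no nonzero holomorphic vector field.
\end{enumerate}
Then there are $k_0$ and $0<c<C<\infty$, depending only on $(X,g)$, such that for all $k\ge k_0$ one has $Z_k<\infty$ and
\begin{equation}\label{eq:gap}
 c\le\lambda_k\le C.
\end{equation}
In particular,
\[
 \Var_{\mu_k}(f)\le\frac1c\sum_{i=1}^N\int_{X^N}|\nabla_if|^2\dd\mu_k,
 \qquad f\in C^\infty(X^N),\quad k\ge k_0.
\]
\end{theorem}

\begin{remark}
On a Fano manifold with a nonzero holomorphic vector field, $Z_k$ is infinite \cite[Proposition 6.5]{Ber18}. The theorem therefore covers every compact K\"ahler--Einstein manifold of nonzero Ricci curvature on which the process can be defined. It shows that \eqref{eq:sde} relaxes in $L^2(\mu_k)$ like $\ee^{-ct}$, and that empirical averages fluctuate at most at the Monte Carlo rate:
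\[
 \Var_{\mu_k}\Bigl(\frac1N\sum_{i=1}^Nu(x_i)\Bigr)\le\frac{\|\nabla u\|_\infty^2}{cN}.
\]
In case (i) we also prove a uniform logarithmic Sobolev inequality for symmetric functions. It gives mixing in time $O(\log N)$ from independent initial points; see Appendix~\ref{app:lsi}.
\end{remark}

\subsection{Our strategy}
Freeze all points except $x_i$. The determinant becomes a multiple of the section $s_i\in H_k$ that vanishes at the frozen points. The conditional law of $x_i$ is thus proportional to
\[
 \ee^{\beta\ph}\dd V,\qquad \ph=\frac1k\log|s_i|^2.
\]
Whatever the degree and position of the divisor of $s_i$, the function $\ph$ lies, up to a constant, in a fixed compact family of quasi-plurisubharmonic functions. We prove one-site estimates on this family and tensorize them. A Dobrushin condition is not at hand for the second step: the natural size of the influence of one point on another is $1/k$, while there are about $k^n$ points.

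For $\beta=1$, a ground-state transform gives a Poincar\'e inequality for all the weights $\ee^{\ph}$. The points are negatively correlated under every conditioning. As a result, passing from two points to $N$ points costs only a factor $2$.

For $\beta=-1$, the weight $\ee^{-\ph}$ need not even be integrable. Here we work with the complex gradient $\xi=(\xi_1,\dots,\xi_N)$ of an eigenfunction. The Ricci form of $\mu_k$ is nonnegative but vanishes off a divisor, so the curvature term in the Bochner--Kodaira formula gives no gap. We use the other term, $\sum_i\|\db\xi_i\|^2$, which splits over the sites. Since $X$ has no holomorphic vector fields, it controls $\xi_i$ wherever $\int\ee^{-\ph}\dd V$ is bounded. On the remaining set we approximate $\xi_i$ by a holomorphic section of bounded degree in each variable. Such a section cannot concentrate on a set of measure $A^{-N}$ if $A$ is large.

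It remains to show that the exceptional set is this small. A very singular section is exponentially close to a subspace of $H_k$ of codimension proportional to $N$. If it vanishes at $N-1$ points, then a fixed fraction of them lie in a small set determined by the others. The resulting large deviation bound also controls $Z_k$.

\subsection{Some state of the art}
For $\beta=1$, Berman proved that the empirical measure converges to the K\"ahler--Einstein volume, with a large deviation principle \cite{Ber17}; see \cite{Ber20} for a survey. For Fano manifolds he conjectured that the existence of a unique K\"ahler--Einstein metric is equivalent to Gibbs stability, that is, to finiteness of $Z_k$ for large $k$. Uniform Gibbs stability implies the existence of the metric \cite{FO,Ber21}; see also \cite[Conjecture 15]{XZ}. Theorem~\ref{thm:main} requires the converse in a quantitative form, so we include a proof (Proposition~\ref{prop:Z}). We do not study the limit of the empirical measure.

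Functional inequalities uniform in $N$ were obtained for regular mean-field interactions by Guillin, Liu, Wu, and Zhang \cite{GLWZ}. Becker and Menegaki proved a uniform gap for weakly coupled Coulomb gases \cite{BM}. Theorem~\ref{thm:onesite} uses their technique of making a one-site estimate independent of the singular set by a ground-state transform. Rosenzweig proved one-site and many-particle logarithmic Sobolev inequalities for the confined planar mean-field Coulomb gas at every temperature \cite{Ros}, and Coulomb gases on tori are treated in \cite{GLNW}.

H\"ormander's estimate gives the sharp symmetric gap of the Ginibre ensemble, as shown by Chafa\"i \cite{Cha} and Suzuki \cite{Suz}. The closest precedent for case (ii) is the uniform gap of Boutiah, Kinzebulatov, and Madou for the attractive planar log gas \cite{BKM}. They also use plurisubharmonicity of the energy, but their gap comes from a Gaussian confinement, which has no counterpart in \eqref{eq:law}. All these results concern pair interactions. We know of no published lower bound on $\lambda_k$, uniform in $k$, on any manifold of dimension $n\ge2$.

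\subsection{Notation}
Let $\omega$ be the K\"ahler--Einstein form, with $\operatorname{Ric}\omega=-\beta\omega$; in case (i) it exists by the Aubin--Yau theorem. Let $\dd V$ be its volume, normalized to mass one. The induced metric $|\cdot|$ on $L$ has curvature $\omega$. Changing $g$ changes $\lambda_k$ by a bounded factor, so we take $g$ to be the Einstein metric. We write $\omega_N$ and $\dd V^N$ for the product form and the product volume. Constants $c,C>0$ may vary between occurrences and never depend on $k$ or $N$.

A function $\ph\not\equiv-\infty$ is $\omega$-psh if its sum with each local potential of $\omega$ is plurisubharmonic. On a connected compact K\"ahler manifold, the $\omega$-psh functions with $\sup\ph=0$ form a compact subset of $L^1$, and for some $\alpha>0$ they satisfy
\begin{equation}\label{eq:skoda}
 \int\ee^{-\alpha\ph}\dd V\le C.
\end{equation}
We refer to \cite{GZ} for these and other basic facts of pluripotential theory.

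Give $H_k$ the $L^2(\mathrm dV)$ norm. For a subspace $W\subset H_k$ with orthonormal basis $\sigma_1,\dots,\sigma_m$, $m\ge1$, set
\[
 \ph_W=\frac1k\log\sum_a|\sigma_a|^2,\qquad D_W(x_1,\dots,x_m)=|\det(\sigma_a(x_j))|^2.
\]
We write $\ph_s=\frac1k\log|s|^2$ for a unit section $s$, and $D=D_{H_k}$. Then $\mu_k\propto D^{\beta/k}\dd V^N$. The function $\ph_W$ is $\omega$-psh and increases with $W$. By the submean inequality,
\begin{equation}\label{eq:sup}
 0\le\sup\ph_W\le C_0
\end{equation}
for a constant $C_0$ depending only on $X$. If $W(x_1)=\{s\in W:s(x_1)=0\}$ differs from $W$, then a basis adapted to $W(x_1)$ gives
\begin{equation}\label{eq:factor}
 D_W(x_1,\dots,x_m)=\ee^{k\ph_W(x_1)}D_{W(x_1)}(x_2,\dots,x_m).
\end{equation}
In particular, $D_W>0$ almost everywhere and $D\le\ee^{C_0kN}$.

\subsection{Organisation of the paper}
Section~\ref{sec:onesite} contains the one-site estimates and Section~\ref{sec:tensor} the two tensorization arguments. Section~\ref{sec:random} bounds the exceptional set and the partition function in the Fano case. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

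\section{Uniform one-site estimates}\label{sec:onesite}

\subsection{Ground-state transform and repulsive weights}
The first estimate will be used on $X$ and on $X^2$.

\begin{theorem}\label{thm:onesite}
Let $(Y,\omega)$ be a connected compact K\"ahler manifold with normalized volume $\dd V$. There is $C$ such that, for every $\omega$-psh function $\ph$, the probability measure $\nu\propto\ee^\ph\dd V$ satisfies
\[
 \Var_\nu(f)+\Ent_\nu(f^2)\le C\int_Y|\nabla f|^2\dd\nu,\qquad f\in C^\infty(Y).
\]
\end{theorem}

\begin{proof}
Every $\omega$-psh function is a decreasing limit of smooth ones \cite{Dem92}, so we may assume that $\ph$ is smooth. Normalize $\int\ee^\ph\dd V=1$. Jensen's inequality and \eqref{eq:skoda} give $0\le\sup\ph\le C$. Hence
\[
 \nu\le C\dd V,\qquad \int\ee^{-\alpha\ph}\dd V\le C,\qquad\int|\ph|\dd V\le C,\qquad \Delta\ph\ge-C.
\]
Write $\cE(f)=\int|\nabla f|^2\dd\nu$.

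\emph{Step 1: a defective inequality.}
Let $\nu(f^2)=1$ and $h=f\ee^{\ph/2}$. Integration by parts gives
\[
 \cE(f)=\int\Bigl(|\nabla h|^2+\bigl(\tfrac14|\nabla\ph|^2+\tfrac12\Delta\ph\bigr)h^2\Bigr)\dd V
 \ge\int|\nabla h|^2\dd V-C.
\]
By the entropy inequality, $-\alpha\int\ph h^2\dd V\le\int h^2\log h^2\dd V+\log\int\ee^{-\alpha\ph}\dd V$. The logarithmic Sobolev inequality for $\dd V$ now yields
\begin{equation}\label{eq:defective}
 \nu(f^2\log f^2)=\int h^2(\log h^2-\ph)\dd V\le C\cE(f)+C.
\end{equation}

\emph{Step 2: a weak Poincar\'e inequality.}
For $M\ge1$ let $\chi=\min\{1,(1+\ph/M)_+\}$. Then $\chi^2\le\ee^{M+\ph}$ and $\int(1-\chi)^2\dd V\le C/M$. Moreover,
\[
 \int|\nabla\chi|^2\dd V\le\frac1{M^2}\int_{\{\ph>-M\}}|\nabla\ph|^2\dd V
 =-\frac1{M^2}\int(\ph+M)_+\Delta\ph\dd V\le\frac CM.
\]
Let $F$ be Lipschitz with $|F|\le R$. Applying the Poincar\'e inequality for $\dd V$ to $\chi F$, we find
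\begin{equation}\label{eq:weak}
 \Var_\nu(F)\le C\Var_{\mathrm dV}(F)\le C\ee^M\cE(F)+CR^2/M.
\end{equation}

\emph{Step 3: tightening.}
We combine the two inequalities in the manner of \cite{RW}. Suppose that $\nu(f)=0$, $\nu(f^2)=1$ and $\cE(f)\le1$. By \eqref{eq:defective}, $\nu(f^2\one_{|f|>R})\le C/\log R\le1/4$ for some $R$ depending only on $Y$. The truncation $F=\max\{-R,\min\{f,R\}\}$ therefore has variance at least $1/4$, and $\cE(F)\le\cE(f)$. Choosing $M$ with $CR^2/M\le1/8$ in \eqref{eq:weak} gives $\cE(f)\ge c$. This is the Poincar\'e inequality. The entropy bound follows from it, from \eqref{eq:defective}, and from Rothaus' inequality $\Ent_\nu(f^2)\le\Ent_\nu((f-\nu(f))^2)+2\Var_\nu(f)$ \cite{Rot}.
\end{proof}

\subsection{Vector fields and attractive weights}
In this subsection we assume (ii). Let $\pi_i:X^N\to X$ be the $i$th projection. We state the next lemma for any number of factors, since it is also needed for tensorization.

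\begin{lemma}\label{lem:hormander}
There is $C_1\ge1$, depending only on $X$, with the following property. Let $N\ge1$, let $\Phi\le0$ be a smooth $\omega_N$-psh function on $X^N$, and let $\xi$ be a smooth section of $\pi_i^*T^{1,0}X$. Then for every Borel set $B\subset X^N$,
\[
 \int_B|\xi|^2\ee^{-\Phi}\le2\int|\db\xi|^2\ee^{-\Phi}
 +C_1^N\Bigl(\int_B\ee^{-\Phi}\Bigr)\Bigl(\int|\xi|^2+\int|\db\xi|^2\ee^{-\Phi}\Bigr),
\]
where all integrals are taken against $\dd V^N$.
\end{lemma}

\begin{proof}
Choose a Hermitian line bundle $F$ on $X$ and holomorphic sections $\sigma_a$ of $F$ with $\sum_a|\sigma_a|^2=1$, such that both $F$ and $T^{1,0}X\otimes F$ have curvature at least $\omega$ in the sense of Nakano. A high tensor power of the Fubini--Study bundle of a projective embedding has these properties. For $I=(a_1,\dots,a_N)$ put $\sigma_I=\sigma_{a_1}(x_1)\cdots\sigma_{a_N}(x_N)$, so that $\sum_I|\sigma_I|^2=1$.

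The bundle $E=\pi_i^*T^{1,0}X\otimes F^{\boxtimes N}$ has Nakano curvature at least $\omega_N$, because its curvature form is block diagonal with respect to the factors. The volume form $\ee^{-\Phi}\dd V^N$ defines a metric on $-K_{X^N}$ of curvature $\omega_N+i\partial\db\Phi\ge0$. Regard $E$-valued $(0,1)$-forms as $(nN,1)$-forms with values in $E\otimes K_{X^N}^{-1}$. H\"ormander's estimate \cite[Chapter VIII, Theorem 6.1]{Dem} then gives sections $u_I$ of $E$ with
\[
 \db u_I=\sigma_I\db\xi,\qquad
 \int|u_I|^2\ee^{-\Phi}\le\int|\sigma_I|^2|\db\xi|^2\ee^{-\Phi}.
\]
The sections $h_I=\sigma_I\xi-u_I$ are holomorphic. Put $|u|^2=\sum_I|u_I|^2$ and $|h|^2=\sum_I|h_I|^2$. Since $\Phi\le0$,
\[
 \int|u|^2\le\int|u|^2\ee^{-\Phi}\le\int|\db\xi|^2\ee^{-\Phi}.
\]
The submean inequality, applied once in each of the $N$ variables, gives
\[
 \sup|h|^2\le C^N\int|h|^2\le2C^N\Bigl(\int|\xi|^2+\int|u|^2\Bigr).
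\]
Now integrate $|\xi|^2\le2|u|^2+2\sup|h|^2$ over $B$ against $\ee^{-\Phi}$.
\end{proof}

\begin{proposition}\label{prop:vector}
For every smooth $\omega$-psh function $\ph$ on $X$ and every smooth $(1,0)$-vector field $\xi$,
\[
 \int_X|\xi|^2\ee^{-\ph}\dd V\le C\Bigl(\int_X\ee^{\sup\ph-\ph}\dd V\Bigr)\int_X|\db\xi|^2\ee^{-\ph}\dd V.
\]
\end{proposition}

\begin{proof}
We may assume $\sup\ph=0$. The elliptic operator $\db^*\db$ on vector fields has trivial kernel by (ii). Hence
\[
 \int|\xi|^2\dd V\le C\int|\db\xi|^2\dd V\le C\int|\db\xi|^2\ee^{-\ph}\dd V.
\]
Apply Lemma~\ref{lem:hormander} with $N=1$ and $B=X$, and note that $\int\ee^{-\ph}\dd V\ge1$.
\end{proof}

\section{Tensorization}\label{sec:tensor}

\subsection{Negative correlation}
In this subsection $\beta=1$. For a subspace $W\subset H_k$ of dimension $m$, and a measurable function $h$ on $X$ bounded between two positive constants, define a probability measure on $X^m$ by
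\[
 \mu_{W,h}\propto D_W^{1/k}\prod_{j=1}^mh(x_j)\dd V^m.
\]
Write $\mu_W=\mu_{W,1}$. By \eqref{eq:factor}, conditioning on one point $x_j$ turns $\mu_{W,h}$ into $\mu_{W(x_j),h}$.

The following is a continuum form of the log-concavity of fractional powers of determinants, due to Anari, Liu, Oveis Gharan, and Vinzant \cite[Theorem 1.7]{ALOV}. The induction step is Oppenheim's \cite{Opp}.

\begin{lemma}\label{lem:negative}
Let $m\ge2$, let $\rho$ be the one-point marginal of $\mu_{W,h}$, and let $Tf(x_1)=\EE[f(x_2)\mid x_1]$. On the functions of mean zero in $L^2(\rho)$,
\[
 -\frac1{m-1}\le T\le0.
\]
\end{lemma}

\begin{proof}
The operator $T$ is a self-adjoint contraction. The lower bound restates $\Var(\sum_jf(x_j))\ge0$. We prove the upper bound by induction on $m$.

Let $m=2$. An orthonormal basis of $W$ defines almost everywhere a map $F$ from $X$ to the projective line, which we identify with the unit sphere of $\mathbb R^3$. Then
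\[
 D_W(x,y)^{1/k}=4^{-1/k}\ee^{\ph_W(x)}\ee^{\ph_W(y)}|F(x)-F(y)|^{2/k}.
\]
By Schoenberg's theorem, the kernel $|p-q|^{a}$ on $\mathbb R^3$, $0<a\le2$, is negative semidefinite on signed measures of mass zero. Thus $\langle f,Tf\rangle\le0$ for bounded $f$ with $\int f\ee^{\ph_W}h\dd V=0$. If $f$ is bounded and $\rho(f)=0$, choose the constant $b$ for which $f-b$ satisfies this constraint. Then $\langle f,Tf\rangle+b^2=\langle f-b,T(f-b)\rangle\le0$.

Let $m\ge3$. Conditioning on $x_3$ and using the induction hypothesis, we get
\[
 \langle f,Tf\rangle=\EE\operatorname{Cov}\bigl(f(x_1),f(x_2)\mid x_3\bigr)+\|Tf\|^2\le\|Tf\|^2.
\]
So $T$ has no spectrum in $(0,1)$. If $1$ belonged to its spectrum on functions of mean zero, it would be an isolated point and hence an eigenvalue. An eigenfunction would satisfy $f(x_1)=f(x_2)$ almost surely. Since $D_W>0$ almost everywhere, it would be constant, and therefore zero.
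\end{proof}

We now apply the induction of Carlen, Carvalho, and Loss \cite{CCL}.

\begin{proposition}\label{prop:repulsive}
Let $\kappa_m$ be the supremum of the Poincar\'e constants of $\mu_W$ over the subspaces $W\subset H_k$ of dimension $m$. Then $\kappa_m\le2\kappa_2$ for $2\le m\le N$.
\end{proposition}

\begin{proof}
Let $m\ge3$, let $f$ be smooth with $\mu_W(f)=0$, and put $f_j=\EE[f\mid x_j]\in L^2(\rho)$. By Lemma~\ref{lem:negative},
\[
 \EE\Bigl(\sum_jf_j(x_j)\Bigr)^2
 =\sum_j\langle f_j,(1-T)f_j\rangle+\Bigl\langle\sum_jf_j,T\sum_jf_j\Bigr\rangle
 \le\frac m{m-1}\sum_j\|f_j\|^2.
\]
Since $\sum_j\|f_j\|^2=\EE[f\sum_jf_j(x_j)]$, the Cauchy--Schwarz inequality gives $\sum_j\|f_j\|^2\le\frac m{m-1}\Var(f)$. Consequently,
\begin{align*}
 m\Var(f)&=\sum_j\EE\Var(f\mid x_j)+\sum_j\|f_j\|^2\\
 &\le(m-1)\kappa_{m-1}\int|\nabla f|^2\dd\mu_W+\frac m{m-1}\Var(f).
\end{align*}
Thus $\kappa_m\le\frac{(m-1)^2}{m(m-2)}\kappa_{m-1}$. The product of these factors over $m\ge3$ equals $2$.
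\end{proof}

\subsection{A Bochner--Kodaira criterion}
We return to case (ii). Let $x^{i\to y}$ be the configuration $x$ with $x_i$ replaced by $y$.

\begin{proposition}\label{prop:criterion}
There is $A\ge2$, depending only on $X$, with the following property. Let $N\ge1$, $\Lambda\ge1$, and let $\Phi\le0$ be a smooth $\omega_N$-psh function on $X^N$. Suppose that for every $i$ the set
\begin{equation}\label{eq:bad}
 B_i=\Bigl\{x:\int_X\exp\Bigl[\sup_z\Phi(x^{i\to z})-\Phi(x^{i\to y})\Bigr]\dd V(y)>\Lambda\Bigr\}
\end{equation}
satisfies $\int_{B_i}\ee^{-\Phi}\dd V^N\le A^{-N}$. Then the probability measure $\mu\propto\ee^{-\Phi}\dd V^N$ satisfies
\[
 \Var_\mu(f)\le A\Lambda\int|\nabla f|^2\dd\mu,\qquad f\in C^\infty(X^N).
\]
\end{proposition}

\begin{proof}
Norms and adjoints are taken in $L^2(\ee^{-\Phi}\dd V^N)$. The operator $\Box=\db^*\db$ on complex functions has discrete spectrum, and its kernel consists of the constants. Let $\lambda$ be its first positive eigenvalue and $u$ an eigenfunction. It suffices to prove $\lambda\ge(C\Lambda)^{-1}$.

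Let $\xi$ be the $(1,0)$-vector field dual to $\db u$. Write $\xi=(\xi_1,\dots,\xi_N)$, where $\xi_i$ is a section of $\pi_i^*T^{1,0}X$. The weighted Bochner--Kodaira formula \cite[Section 2.4]{Fut} states that
\[
 \|\Box u\|^2=\|\db\xi\|^2+\int\mathcal R(\xi,\bar\xi)\ee^{-\Phi}\dd V^N,
\]
where $\mathcal R$ is the Hermitian form associated with $\operatorname{Ric}\omega_N+i\partial\db\Phi=\omega_N+i\partial\db\Phi\ge0$. Since $\|\Box u\|^2=\lambda\|\xi\|^2$, we obtain
\begin{equation}\label{eq:bochner}
 \sum_i\|\db\xi_i\|^2\le\lambda\sum_i\|\xi_i\|^2.
\end{equation}

Membership in $B_i$ does not depend on $x_i$. Proposition~\ref{prop:vector}, applied in the variable $x_i$, gives
\[
 \int_{B_i^c}|\xi_i|^2\ee^{-\Phi}\dd V^N\le C\Lambda\|\db\xi_i\|^2.
\]
If $A\ge2C_1$, then Lemma~\ref{lem:hormander} and $\Phi\le0$ give
\[
 \int_{B_i}|\xi_i|^2\ee^{-\Phi}\dd V^N\le2\|\db\xi_i\|^2+\tfrac12\bigl(\|\xi_i\|^2+\|\db\xi_i\|^2\bigr).
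\]
Adding the two bounds, we find $\|\xi_i\|^2\le(2C\Lambda+5)\|\db\xi_i\|^2$. Sum over $i$ and use \eqref{eq:bochner}.
\end{proof}

\section{Sections vanishing at random points}\label{sec:random}

Throughout this section we assume (ii), and $\PP$ and $\EE$ refer to the product measure $\dd V^N$. Almost surely there is a unit section $s_i\in H_k$, unique up to a phase, that vanishes at all $x_j$ with $j\ne i$.

\subsection{Large deviations for the singularities}

\begin{theorem}\label{thm:tail}
For every integer $m\ge1$ there are $c_m,C_m>0$ such that, for all sufficiently large $k$, all $i$ and all $t\ge0$,
\[
 \PP\Bigl(\int_X\ee^{-m\ph_{s_i}}\dd V\ge\ee^t\Bigr)\le C_m^N\ee^{-c_mtN}.
\]
\end{theorem}

\begin{proof}
Take $i=N$, and put $s=s_N$ and $\eps=1/(4m)$. Constants may depend on $m$. After enlarging $C_m$, we may assume that $t$ exceeds a large constant.

We first choose charts. Fix $\ell$ such that $jL$ is very ample for all $j\ge\ell$. Near any point there are nonvanishing sections $\tau_j\in H_j$, $\ell\le j<2\ell$, and coordinates $z_a=\sigma_a/\tau_\ell$ with $\sigma_a\in H_\ell$. After rescaling, we obtain finitely many such charts, each containing $\{|z|\le3\}$, whose unit balls cover $X$. Choose a set $\mathcal N_t$ of at most $C\ee^{2nt}$ points of these unit balls such that the coordinate balls $B(p,\ee^{-t})$, $p\in\mathcal N_t$, cover $X$.

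\emph{Step 1: the section is small on a ball.}
We claim that $\int\ee^{-m\ph_s}\dd V\ge\ee^t$ implies
\begin{equation}\label{eq:smallball}
 \sup_{B(p,\ee^{-t})}\ph_s<-\eps t
\end{equation}
for some $p\in\mathcal N_t$. Suppose that \eqref{eq:smallball} fails at $p$. Let $v\le C$ be the sum of $\ph_s$ and a fixed bounded potential of $\omega$ on the chart. It is plurisubharmonic, so $M(\tau)=\max_{\bar B(p,\ee^{-\tau})}v$ is convex in $\tau\ge0$. Hence
\[
 M(t-2)-M(t)\le\frac2t\bigl(M(0)-M(t)\bigr)\le2\eps+\frac Ct\le3\eps.
\]
Choose $y\in\bar B(p,\ee^{-t})$ with $v(y)=M(t)$. Then $m(v-v(y))\le3/4$ on the ball $B(y,4\ee^{-t})\subset B(p,\ee^{2-t})$. By \cite[Theorem 4.4.5]{Hor}, a plurisubharmonic function $w<1$ on the unit ball with $w(0)=0$ satisfies $\int_{|z|<1/2}\ee^{-w}\le C$. After scaling,
\[
 \int_{B(p,\ee^{-t})}\ee^{-m\ph_s}\dd V\le C\ee^{-2nt}\ee^{-mv(y)}\le C\ee^{-2nt}\ee^{t/4}.
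\]
If this holds for all $p\in\mathcal N_t$, then $\int\ee^{-m\ph_s}\dd V\le C\ee^{t/4}<\ee^t$. This proves the claim.

\emph{Step 2: the section is close to a subspace of large codimension.}
Fix $p\in\mathcal N_t$. Write $k=q\ell+j$ with $\ell\le j<2\ell$, and put $e=\tau_j\tau_\ell^q\in H_k$. Then $C^{-k}\le|e|\le C^k$ on the chart. For each multi-index $\kappa$ with $|\kappa|\le q$, the product $(z-p)^\kappa e$ extends to an element of $H_k$ of supremum norm at most $C^k$.

Let $d=\lfloor\eps k/(4\ell)\rfloor$, which is at most $q$ for large $k$. Let $W_p\subset H_k$ consist of the sections vanishing to order greater than $d$ at $p$. The sections just constructed realize all jets of order $d$, so
\[
 r:=\operatorname{codim}W_p=\binom{d+n}{n}\ge cN.
\]
Assume \eqref{eq:smallball}, that is, $|s|\le\ee^{-\eps tk/2}$ on $B(p,\ee^{-t})$. Expand $s=e\sum_\kappa a_\kappa(z-p)^\kappa$. For $|\kappa|\le d$, Cauchy's estimates give
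\[
 |a_\kappa|\le C^k\ee^{-\eps tk/2}\ee^{td}\le C^k\ee^{-\eps tk/4}.
\]
Subtracting these terms from $s$, we obtain an element of $W_p$ at uniform distance at most $C^k\ee^{-\eps tk/4}\le1/2$ from $s$. After normalization, it becomes a unit section $s'\in W_p$ with
\begin{equation}\label{eq:almost}
 |s'(x_j)|\le\delta:=2C^k\ee^{-\eps tk/4},\qquad 1\le j\le N-1.
\end{equation}
In particular $W_p\ne0$.

\emph{Step 3: $r$ of the points are constrained by the others.}
We use a sample compression argument in the sense of \cite{LW}. For $J\subset\{1,\dots,N-1\}$ with $|J|=N-r-1$, let $s_J$ be the unit section of $W_p$ vanishing at $x_j$ for all $j\in J$. It is almost surely unique up to a phase.

Let $v_j\in W_p^*$ be evaluation at $x_j$ in a unit frame, and let $v_J=\bigwedge_{j\in J}v_j$. Choose $J$ to maximize $|v_J|$. For $l\notin J$, the form $v_J\wedge v_l$ has top degree on $W_p$, so contraction with a unit vector preserves its norm. Contracting once with $s_J$ and once with $s'$, we get
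\[
 |s_J(x_l)|\,|v_J|=|v_J\wedge v_l|
 \le\sum_{j\in J\cup\{l\}}|s'(x_j)|\,|v_{(J\cup\{l\})\setminus\{j\}}|\le N\delta\,|v_J|.
\]
Thus \eqref{eq:almost} implies that, for some $J$,
\begin{equation}\label{eq:compress}
 \ph_{s_J}(x_l)\le C-\eps t/2\qquad\text{for all }l\in\{1,\dots,N-1\}\setminus J.
\end{equation}

Now fix $p$ and $J$. The $r$ points $x_l$ in \eqref{eq:compress} are independent of each other and of $s_J$. By \eqref{eq:skoda} and \eqref{eq:sup}, the probability of \eqref{eq:compress} is at most $(C\ee^{-\alpha\eps t/2})^r$. Summing over $p$ and $J$ bounds the probability in the theorem by
\[
 C\ee^{2nt}\,2^N\bigl(C\ee^{-\alpha\eps t/2}\bigr)^r.
\]
Since $cN\le r\le N$, this proves the theorem for large $k$.
\end{proof}

\subsection{Integrability along flags}
The existence of the Einstein metric is used in an essential way only in the next lemma.

\begin{lemma}\label{lem:diameter}
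There are $\gamma_0>1$ and $C$ such that every compact set $S\subset X$ of positive volume satisfies
\[
 \log V(S)\le\gamma_0\lim_{k\to\infty}\frac1{kN}\log\sup_{S^N}D+C.
\]
\end{lemma}

\begin{proof}
For a bounded $\omega$-psh function $u$, put $\omega_u=\omega+i\partial\db u$ and
\[
 E(u)=\frac1{(n+1)\int\omega^n}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j}.
\]
Under (ii), the Moser--Trudinger inequality of Tian \cite{Tian} and Phong, Song, Sturm, and Weinkove \cite[Theorem 1]{PSSW} gives $a>0$ with
\begin{equation}\label{eq:MT}
 \log\int\ee^{-u}\dd V\le-E(u)-a\Bigl(\int u\dd V-E(u)\Bigr)+C.
\end{equation}
It extends from smooth to bounded potentials by decreasing approximation.

Let $u$ be the upper semicontinuous regularization of the supremum of all $\omega$-psh functions that are nonpositive on $S$. It is bounded and $\omega$-psh, it vanishes on $S$ off a pluripolar set, and $\int u\,\omega_u^n=0$ \cite{GZ}. Hence $E(u)\le\frac n{n+1}\sup u$. Since $\int u\dd V\ge\sup u-C$, inequality \eqref{eq:MT} yields
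\[
 \log V(S)\le\log\int\ee^{-u}\dd V\le-(1+a/n)E(u)+C.
\]
By the transfinite diameter theorem of Berman and Boucksom \cite[Corollary A]{BB}, the limit in the lemma exists and equals $-E(u)$. Take $\gamma_0=1+a/n$.
\end{proof}

For an integer $b\le N$, divide $\{1,\dots,N\}$ into consecutive blocks $I_1,\dots,I_b$ of sizes $\lfloor N/b\rfloor$ or $\lceil N/b\rceil$. Let $j_l$ be the first element of $I_l$, and put $j_{b+1}=N$.

\begin{lemma}\label{lem:flag}
Fix $b\ge1$ and $0<\gamma_1<\gamma_0$. There is $C$ such that, for all sufficiently large $k$ and every flag $H_k=W_1\supset\dots\supset W_N$ with $\dim W_j=N-j+1$,
\[
 \int_X\exp\Bigl[-\frac{\gamma_1}b\sum_{l=1}^b\ph_{W_{j_l}}\Bigr]\dd V\le C.
\]
\end{lemma}

\begin{proof}
Otherwise the integrals tend to infinity along a sequence of flags with $k\to\infty$. By compactness and \eqref{eq:sup}, we may assume that $\ph_{W_{j_l}}$ converges in $L^1$ to an $\omega$-psh function $u_l\le C_0$ for each $l$.

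Compute $D$ in an orthonormal basis with $e_j\in W_j$, and expand the determinant. For a compact set $S$ of positive volume, this gives
\[
 \frac1{kN}\log\sup_{S^N}D\le\frac{2\log N}k+\sum_{l=1}^b\frac{|I_l|}N\sup_S\ph_{W_{j_l}}.
\]
By Hartogs' lemma, $\limsup_k\sup_S\ph_{W_{j_l}}\le\sup_Su_l$. Lemma~\ref{lem:diameter} therefore gives
\[
 V(S)\le C\exp\Bigl[\frac{\gamma_0}b\sum_l\sup_Su_l\Bigr].
\]
For nonnegative integers $a_1,\dots,a_b$, apply this to compact subsets of the set where $a_l\le C_0-u_l<a_l+1$ for all $l$. By inner regularity, that set has volume at most $C\exp(-\gamma_0\sum_la_l/b)$. Summing over the $a_l$, we see that $u=\frac1b\sum_lu_l$ satisfies $\ee^{-\gamma u}\in L^1$ for every $0<\gamma<\gamma_0$.

The semicontinuity theorem of Demailly and Koll\'ar \cite[Main Theorem 0.2]{DK} states that then $\ee^{-\gamma_1v}\to\ee^{-\gamma_1u}$ in $L^1$ whenever $\omega$-psh functions $v$ converge to $u$ in $L^1$. This is a contradiction.
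\end{proof}

\subsection{The partition function}
The next bound transfers Theorem~\ref{thm:tail} from independent points to $\mu_k$.

\begin{proposition}\label{prop:Z}
For $1\le\gamma<\gamma_0$ there is $C$ such that $\EE[D^{-\gamma/k}]\le C^N$ for all sufficiently large $k$.
\end{proposition}

\begin{proof}
Choose $\gamma_1\in(\gamma,\gamma_0)$, then an integer $m$, and then an integer $b$, such that
\begin{equation}\label{eq:parameters}
 \theta:=1-\frac\gamma{\gamma_1}-\frac\gamma m>0,\qquad \frac{3\gamma}b\le\frac{\theta c_m}2.
\end{equation}
Here $c_m$ is the constant of Theorem~\ref{thm:tail}. Constants $C$ may depend on these choices.

Let $W_j$ be the space of sections vanishing at $x_1,\dots,x_{j-1}$, and let $\ph_j=\ph_{W_j}$. Almost surely these spaces form a complete flag. By \eqref{eq:factor},
\begin{equation}\label{eq:sequential}
 \frac1k\log D=\sum_{j=1}^N\ph_j(x_j),\qquad \ph_1\ge\dots\ge\ph_N=\ph_{s_N}.
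\end{equation}
For integers $t\ge1$, let $\Omega_t$ be the event
\[
 t-1\le\max_i\log^+\int\ee^{-m\ph_{s_i}}\dd V<t.
\]
These events are invariant under permutations of the points. By Theorem~\ref{thm:tail}, they cover $X^N$ up to a null set, and
\begin{equation}\label{eq:Omega}
 \PP(\Omega_t)\le C^N\ee^{-c_mtN}.
\end{equation}

\emph{Step 1: reduction to a finite-dimensional family.}
We use Demailly's approximation \cite{Dem92}; see also \cite[Appendix]{GZ}. Fix a sufficiently large integer $m'>m$. For an $\omega$-psh function $\ph\le C_0$ with $\int\ee^{-m\ph}\dd V\le\ee^t$, put
\[
 \psi(y)=\frac1m\log\sup\Bigl\{|\sigma(y)|^2:\sigma\in H_{m'},\ \int|\sigma|^2\ee^{-m\ph}\dd V\le1\Bigr\}-C_2,
\]
where the constant $C_2$ is chosen so that $\psi\le0$ for all such $\ph$. The map $\ph\mapsto\psi$ is increasing, and
\begin{equation}\label{eq:demailly}
 \psi\ge\ph-C,\qquad\int\ee^{m(\psi-\ph)}\dd V\le C.
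\end{equation}
The first bound is the Ohsawa--Takegoshi theorem for extension from a point. The second holds because the supremum equals $\sum_a|\sigma_a(y)|^2$ for a basis that is orthonormal in the weighted norm.

Let $(f_a)$ be a fixed basis of $H_{m'}$, and let $\Xi(y)$ be the Hermitian matrix $(\langle f_a(y),f_{a'}(y)\rangle)$. Inverting the weighted Gram matrix of $(f_a)$, we can write
\begin{equation}\label{eq:Q}
 \psi=\frac1m\log\operatorname{tr}(Q\,\Xi),\qquad C^{-1}\ee^{-t}\le Q\le C,
\end{equation}
with $Q$ Hermitian. This has two consequences. First, $\psi\ge-M$ with $M:=t+C$, because $H_{m'}$ has no base points. Second, a $\frac12C^{-1}\ee^{-t}$-net of the matrices in \eqref{eq:Q} provides a deterministic family of at most $\ee^{Ct}$ functions that approximates every such $\psi$ uniformly within $1$.

Let $\psi_j$ be the approximation of $\ph_j$. By \eqref{eq:sequential}, $D^{-1/k}=\ee^{R+U}$, where
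\[
 R=\sum_j(\psi_j-\ph_j)(x_j),\qquad U=-\sum_j\psi_j(x_j).
\]
The functions $\ph_j$ and $\psi_j$ depend only on $x_1,\dots,x_{j-1}$. Integrating successively in $x_N,\dots,x_1$ and using \eqref{eq:demailly}, we get
\begin{equation}\label{eq:R}
 \EE\,\ee^{mR}\le C^N.
\end{equation}

\emph{Step 2: a balanced ordering.}
Let $\mathcal A$ be the class of preimages under $\Xi$ of open half-spaces. Let $G$ be the event that, for all $S\in\mathcal A$ and $1\le l\le b$,
\[
 \frac1{|I_l|}\sum_{j\in I_l}\one_S(x_j)\le\frac1N\sum_{j=1}^N\one_S(x_j)+\frac1b.
\]
The class $\mathcal A$ has finite Vapnik--Chervonenkis dimension, so it cuts out at most $(N+1)^C$ subsets of any $N$ points \cite{VC}. Fix a configuration and permute it at random. Hoeffding's inequality for sampling without replacement \cite{Hoe} shows that the result lies outside $G$ with probability at most $b(N+1)^C\exp(-2\lfloor N/b\rfloor/b^2)$. This is less than $1/2$ for large $k$. Since $D$, $\Omega_t$ and $\PP$ are symmetric,
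\begin{equation}\label{eq:symmetrize}
 \EE[D^{-\gamma/k}\one_{\Omega_t}]\le2\,\EE[D^{-\gamma/k}\one_{\Omega_t\cap G}].
\end{equation}

\emph{Step 3: comparison with a product measure.}
Work on $\Omega_t\cap G$. By \eqref{eq:sequential}, $\int\ee^{-m\ph_j}\dd V\le\ee^t$ for every $j$. The functions $w_l=-\psi_{j_l}$, $1\le l\le b+1$, therefore take values in $[0,M]$, and their strict superlevel sets belong to $\mathcal A$. For $j\in I_l$ we have $-\psi_j\le w_{l+1}$. The layer-cake formula gives
\[
 -\sum_{j\in I_l}\psi_j(x_j)\le\frac{|I_l|}N\sum_{j=1}^Nw_{l+1}(x_j)+\frac{|I_l|M}b.
\]
Put $w=\frac1b\sum_{l=1}^bw_l$ and sum over $l$. Using $|I_l|\le N/b+1$, $w_{b+1}\le w_1+M$ and $N\ge b^2$, we obtain
\[
 U\le\sum_{j=1}^Nw(x_j)+\frac{3NM}b.
\]
By Lemma~\ref{lem:flag} and \eqref{eq:demailly}, $\int\ee^{\gamma_1w}\dd V\le C$. By Step 1, $w$ is thus uniformly within $1$ of a member of a deterministic family $\mathcal F_t$ of at most $\ee^{Ct}$ functions $w'$, each with $\int\ee^{\gamma_1w'}\dd V\le C$. Therefore
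\begin{equation}\label{eq:U}
 \EE[\ee^{\gamma_1U}\one_{\Omega_t\cap G}]
 \le C^N\ee^{3\gamma_1Nt/b}\sum_{w'\in\mathcal F_t}\Bigl(\int\ee^{\gamma_1w'}\dd V\Bigr)^N
 \le C^N\ee^{Ct+3\gamma_1Nt/b}.
\end{equation}

\emph{Step 4: summation.}
Apply H\"older's inequality with exponents $m/\gamma$, $\gamma_1/\gamma$ and $1/\theta$ to the right side of \eqref{eq:symmetrize}. By \eqref{eq:R}, \eqref{eq:U} and \eqref{eq:Omega},
\[
 \EE[D^{-\gamma/k}\one_{\Omega_t}]\le C^N\exp\Bigl(Ct+\frac{3\gamma Nt}b-\theta c_mNt\Bigr).
\]
By \eqref{eq:parameters}, the right side is at most $C^N\ee^{-t}$ once $k$ is large, uniformly in $t$. Sum over $t\ge1$.
\end{proof}

\section{Many-particle proof}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{The lower bound in case (i).}
If $\dim W=2$, then $\frac1k\log D_W$ is $\omega_2$-psh on $X^2$. Theorem~\ref{thm:onesite} with $Y=X^2$ bounds $\kappa_2$ independently of $k$. Since $\mu_k=\mu_{H_k}$, Proposition~\ref{prop:repulsive} gives $\lambda_k\ge1/(2\kappa_2)$.

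\emph{The lower bound in case (ii).}
By Proposition~\ref{prop:Z}, $Z_k$ is finite for large $k$. For $0<\eps\le1$ put
\[
 \Phi_\eps=\frac1k\log(D+\eps)-(C_0+1)N,\qquad\mu_{k,\eps}\propto\ee^{-\Phi_\eps}\dd V^N.
\]
The function $\Phi_\eps$ is smooth, and it is nonpositive because $D\le\ee^{C_0kN}$. It is $\omega_N$-psh because $\log D$ and $\log\eps$ are both $k\omega_N$-psh.

For almost every $x$ we have $D(x^{i\to y})=a|s_i(y)|^2$, with $a>0$ independent of $y$. Moreover,
\[
 \frac{a\sup|s_i|^2+\eps}{a|s_i(y)|^2+\eps}\le\frac{\sup|s_i|^2}{|s_i(y)|^2}.
\]
Let $B_i$ be the set \eqref{eq:bad} for $\Phi_\eps$ and a threshold $\Lambda\ge\ee^{C_0}$. By the last display and \eqref{eq:sup}, it is contained, up to a null set, in
\[
 \Bigl\{\int\ee^{-\ph_{s_i}}\dd V\ge\Lambda\ee^{-C_0}\Bigr\}.
\]
Fix $\gamma\in(1,\gamma_0)$. H\"older's inequality, Proposition~\ref{prop:Z}, and Theorem~\ref{thm:tail} with $m=1$ give
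\[
 \int_{B_i}\ee^{-\Phi_\eps}\dd V^N
 \le\ee^{(C_0+1)N}\,\EE[D^{-\gamma/k}]^{1/\gamma}\,\PP(B_i)^{1-1/\gamma}
 \le\bigl(C\Lambda^{-c}\bigr)^N.
\]
Here $c$ and $C$ do not depend on $k$, $\eps$ or $\Lambda$. Fix $\Lambda$ so large that $C\Lambda^{-c}\le1/A$. Proposition~\ref{prop:criterion} then yields
\[
 \Var_{\mu_{k,\eps}}(f)\le A\Lambda\int|\nabla f|^2\dd\mu_{k,\eps}.
\]
As $\eps\downarrow0$, the measures $\mu_{k,\eps}$ converge to $\mu_k$ in total variation, by monotone convergence. Hence $\lambda_k\ge1/(A\Lambda)$.

\emph{The upper bound.}
Fix a nonconstant $u\in C^\infty(X)$ and take $f(x)=u(x_1)$. Its energy is at most $\|\nabla u\|_\infty^2$. Its variance is at least the mean of its conditional variance given $x_2,\dots,x_N$.

In case (i), the conditional densities have the form $\ee^\ph/\int\ee^\ph\dd V$ with $\ph$ an $\omega$-psh function. Such densities form a compact subset of $L^1$ and are positive almost everywhere. The conditional variances are therefore bounded below.

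In case (ii), $\mu_{k,\eps}(B_1)\le A^{-N}\le1/2$, since $\int\ee^{-\Phi_\eps}\dd V^N\ge1$. Off $B_1$, the conditional density of $x_1$ is at least $1/\Lambda$. Thus $\Var_{\mu_{k,\eps}}(f)\ge\Var_{\mathrm dV}(u)/(2\Lambda)$, and we let $\eps\downarrow0$. This proves \eqref{eq:gap}.
\end{proof}

\begin{remark}[Constants and scope]
In case (ii) the constants are not effective, because Lemma~\ref{lem:flag} is proved by compactness. The argument for case (i) uses only that the exponent $\beta/k$ is at most one and that the weights have a uniform lower curvature bound. It therefore also applies to the measures $D^{\beta/k}\dd V^N$ of any Hermitian holomorphic line bundle on a connected compact K\"ahler manifold, for fixed $\beta>0$, whenever $k\ge\beta$ and $N\ge2$.
\end{remark}

\appendix

\section{The logarithmic Sobolev inequality in the repulsive case}\label{app:lsi}

\begin{theorem}\label{thm:lsi}
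If $K_X$ is ample, there is $C$ such that
\[
 \Ent_{\mu_k}(f^2)\le C\,\cE_k(f,f)
\]
for all $k$ with $N_k\ge1$ and all symmetric $f\in C^\infty(X^N)$.
\end{theorem}

\begin{proof}
We follow the passage from log-concavity to entropy factorization in \cite{CGM,AJKPV}. Let $\dim W=m\ge2$, let $\rho$ be the marginal of $\mu_W$, and let $h$ be bounded between two positive constants. For $0\le t\le1$ put
\[
 h_t=1+t(h-1),\qquad u_t=\frac{h-1}{h_t},\qquad G(t)=\int\prod_jh_t(x_j)\dd\mu_W.
\]
With expectations taken under $\mu_{W,h_t}$, Lemma~\ref{lem:negative} gives
\[
 \frac{G''}G=m(m-1)\EE[u_t(x_1)u_t(x_2)]\le m(m-1)\bigl(\EE u_t(x_1)\bigr)^2=\frac{m-1}m\Bigl(\frac{G'}G\Bigr)^2.
\]
So $G^{1/m}$ is concave. Comparison with its tangent at $0$ shows that $G(1)\le\rho(h)^m$.

Let $F$ be positive, continuous and symmetric, with $\mu_W(F)=1$, and take $h=\EE[F\mid x_1]$. Then $G(1)\le1$, and the entropy inequality gives
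\[
 \Ent_{\mu_W}(F)\ge\int F\sum_j\log h(x_j)\dd\mu_W-\log G(1)\ge m\Ent_\rho(h).
\]
Let $\Ent_j$ denote entropy in $x_j$, conditionally on all other points. We claim that
\[
 \Ent_{\mu_W}(F)\le m\,\EE\Ent_m(F)=\sum_j\EE\Ent_j(F).
\]
For $m=1$ this is an equality. For $m\ge2$ it follows by induction from
\[
 \Ent_{\mu_W}(F)=\Ent_\rho(h)+\EE\Ent(F\mid x_1)\le\frac1m\Ent_{\mu_W}(F)+(m-1)\EE\Ent_m(F).
\]
Apply the claim with $W=H_k$ and $F$ proportional to $f^2+\eps$. Bound each conditional entropy by Theorem~\ref{thm:onesite} with $Y=X$, and let $\eps\downarrow0$.
\end{proof}

By \eqref{eq:factor}, \eqref{eq:sup} and \eqref{eq:skoda}, the relative entropy of $\dd V^N$ with respect to $\mu_k$ is
\[
 \log\int D^{1/k}\dd V^N-\frac1k\int\log D\dd V^N\le CN.
\]
The dynamics preserves symmetry. When it starts from $\dd V^N$, Theorem~\ref{thm:lsi} therefore bounds the relative entropy at time $t$ by $CN\ee^{-ct}$. By Pinsker's inequality, the law is within $\delta$ of $\mu_k$ in total variation after a time $O(\log(N/\delta))$.

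\end{document}
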